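\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\sch}{\mathrm{sch}}

\begin{document}

\begin{flushright}
Claude. Autonomous unpublished manuscript
\end{flushright}
\bigskip
\begin{center}
{\Large \textbf{Plethystics and instantons on quotient surfaces}}
\end{center}

\vspace{5mm}
\begin{abstract}
We prove a plethystic formula for the five-dimensional $U(1)$ partition
function with adjoint matter on $\C^2/\Gamma$, for every finite subgroup
$\Gamma$ of $GL_2(\C)$, and settle conjectures of Gusein-Zade, Luengo and
Melle-Hern\'andez and of Walsh and Warnaar.
\end{abstract}

\section*{}

Instanton sums on $\C^2/\Z_k$ have lately been studied as hook length
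identities. Noma, Nakatsu and Tamakoshi \cite{NNT} proposed, on the evidence of
its first coefficients, that the five-dimensional $U(1)$ partition function is a
plethystic exponential. With adjoint matter, the case $k=1$ is the formula of
\cite{RW,CRV}, and its elliptic version is due to Waelder \cite{Wa}.
Walsh and Warnaar \cite{WW} conjectured the extension to all $k$ and all
$k$-cores, and Albion Ferlinc and Wen \cite{AW} proved it for $k\ge3$.
Its elliptic version was left open in both papers.
All these works concern subgroups of $SL_2$. For other subgroups of $GL_2$ the
moduli spaces need not be symplectic, and even their Betti numbers are only
partly understood \cite{BZ,Gao}. For $\Z_3$ acting by scalars, a product formula
for the Betti numbers was conjectured in 2009 \cite{GLM}, and the highest ones
were obtained in \cite{CR}.

In this note we prove one formula for all finite subgroups of $GL_2$, including
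non-abelian groups and groups with reflections. It keeps the mass and the torus
parameters, and it implies the conjecture of \cite{GLM}. The same proof gives the
elliptic formula for all finite subgroups of $SL_2$.

We first define the partition function. Let $\Gamma\subset GL_2(\C)$ have order
$k$, let $\Gamma_0=\Gamma\cap SL_2$ have order $r$, and put $m=k/r$. The instanton
moduli spaces are the smooth varieties $H_N=\Hilb^N(\C^2)^\Gamma$.
If $\Gamma$ is diagonal, let $\T$ be the diagonal torus, acting on the
coordinates with weights $t_1,t_2$. Otherwise let $\T$ be the group of scalars,
so that $t_1=t_2$. For a smooth $\T$-variety $X$ we write
\begin{equation}
\chi(X)=\sum_{i,j}(-1)^i(-y)^j\,\mathrm{ch}_\T\,H^i(X,\Omega^j_X)
\end{equation}
for the equivariant $\chi_{-y}$ genus, evaluated by localization as a rational
function. The variable $y$ is the mass fugacity of the adjoint matter, and $y=0$
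gives the pure gauge theory.

The moduli spaces fall into sectors according to the action of $\Gamma_0$.
On the representation ring of $\Gamma_0$ consider the form
$(v,v')=\dim\mathrm{Hom}_{\Gamma_0}(v,(2-\C^2)\otimes v')$.
Let $\delta$ be the regular representation, and let $Q$ be the root lattice,
spanned by the non-trivial irreducible representations. For $\beta\in Q$, let
$M(\beta,n)$ be the variety of $\Gamma_0$-invariant ideals $I$ with
\begin{equation}
\C[x_1,x_2]/I\simeq\beta+\Bigl(\tfrac12(\beta,\beta)+n\Bigr)\delta .
\label{eq;sector}
\end{equation}
These ideals have colength $N_\beta+rn$, where
$N_\beta=\dim\beta+r(\beta,\beta)/2$. The group $\Gamma$ acts on $Q$ by
conjugation, and it preserves $M(\beta,n)$ when $\beta$ lies in the invariant
sublattice $Q^\Gamma$. The partition function is
\begin{equation}
Z=\sum_{N\ge0}\nu^{N/k}\chi(H_N)=\sum_{\beta\in Q^\Gamma}\nu^{N_\beta/k}Z_\beta,
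\qquad
Z_\beta=\sum_{n\ge0}\nu^{n/m}\chi\bigl(M(\beta,n)^\Gamma\bigr).
\end{equation}
For diagonal $\Gamma$ the sectors $\beta$ correspond to the $r$-cores $\omega$,
and localization gives
\begin{equation}
Z_\beta=\sum_{\lambda_{\mathrm{core}}=\omega}\nu^{(|\lambda|-|\omega|)/k}
\prod_{s\in\lambda}\ \prod_{w}\phi_0(w),
\qquad \phi_0(w)=\frac{1-yw}{1-w}.
\label{eq;hook sum}
\end{equation}
Here $w$ runs over those of the two characters $t_1^{l(s)+1}t_2^{-a(s)}$ and
$t_1^{-l(s)}t_2^{a(s)+1}$ that are trivial on $\Gamma$, and $a(s),l(s)$ are the
arm and leg lengths of the box $s$.

Our plethystic exponential acts on all the variables, including $\nu$:
\begin{equation}
PE(f)=\exp\Bigl(\sum_{j\ge1}\frac1j f(\nu^j,y^j,t_1^j,t_2^j)\Bigr).
\end{equation}
If a linear map has eigenvalues $e^{2\pi i\alpha_j}$ with $0\le\alpha_j<1$, its
age is $\sum_j\alpha_j$. For $\gamma\in\Gamma$, let $A_\gamma$ be its age, with
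integer part $\lfloor A_\gamma\rfloor$ and fractional part $\{A_\gamma\}$. Let
$Z_\Gamma(\gamma)$ be its centralizer and $L_\gamma\subset\C^2$ its fixed space.
The Molien series
\begin{equation}
\chi_\gamma=\frac1{|Z_\Gamma(\gamma)|}\sum_{c\in Z_\Gamma(\gamma)}
\frac{\det(1-y\,ct\,|\,L_\gamma^*)}{\det(1-ct\,|\,L_\gamma^*)},\qquad t\in\T,
\end{equation}
counts the invariant differential forms on $L_\gamma$. It equals $1$ when
$L_\gamma=0$. The main result is the following.

\medskip\noindent
\fbox{\begin{minipage}{0.97\textwidth}
For every finite $\Gamma\subset GL_2(\C)$ and every $\beta\in Q^\Gamma$,
\begin{equation}
Z_\beta=PE(f_\Gamma),\qquad
f_\Gamma=\frac1{1-y\nu}\sum_{[\gamma]}
\nu^{1-\{A_\gamma\}}\,y^{\lfloor A_\gamma\rfloor}\,\chi_\gamma ,
\label{eq;main}
\end{equation}
where $[\gamma]$ runs over the conjugacy classes of $\Gamma$. Consequently
$Z=\Theta_\Gamma\,PE(f_\Gamma)$, with
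$\Theta_\Gamma=\sum_{\beta\in Q^\Gamma}\nu^{N_\beta/k}$.
\end{minipage}}
\medskip

For $\Gamma=\Z_k\subset SL_2$, every $\gamma\ne1$ has age one, so
$f_\Gamma=\nu(\chi_1+(k-1)y)/(1-y\nu)$. At $y=0$ this becomes
\begin{equation}
f_\Gamma=\nu\,\frac{1-t_1^kt_2^k}{(1-t_1^k)(1-t_2^k)(1-t_1t_2)},
\end{equation}
and the sector $\beta=0$ gives the formula of \cite{NNT}. For general $y$ we
obtain Conjecture 8.1 of \cite{WW}, whose variables are
$(q,t,u,T)=(t_2,t_1^{-1},y,y\nu)$. This includes the case $k=2$, which is not
covered by \cite{AW}.

Sending $t_1,t_2$ to zero gives the Betti numbers. The odd ones vanish, and
\begin{equation}
\sum_{N,i}b_{2i}(H_N)\,y^i\nu^{N/k}
=\Theta_\Gamma\prod_{[\gamma]}\prod_{j\ge0}
\frac1{1-y^{\,j+\lfloor A_\gamma\rfloor}\,\nu^{\,j+1-\{A_\gamma\}}}
\label{eq;betti}
\end{equation}
for every finite $\Gamma\subset GL_2(\C)$. For diagonal $\Gamma$, setting
$y=[\mathbb A^1]$ gives the classes of the punctual parts of the $H_N$ in the
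Grothendieck ring of varieties. See Appendix \ref{sec;betti} for both statements.
We recall that P.~Johnson has conjectured in lectures a product over ages of this
shape for abelian $\Gamma$, but we have no printed reference for it.

For subgroups of $SL_2$ the formula has an elliptic deformation. Put
\begin{equation}
\theta(w)=\prod_{j\ge0}(1-p^jw)(1-p^{j+1}w^{-1}),\qquad
\phi(w)=\frac{\theta(yw)}{\theta(w)} .
\end{equation}
Let $\E(X)$ be the equivariant elliptic genus, obtained by replacing $\phi_0$
with $\phi$ in the localization formula for $\chi(X)$. Let $PE$ act on $p$ as well.

\medskip\noindent
\fbox{\begin{minipage}{0.97\textwidth}
For every finite $\Gamma\subset SL_2(\C)$ and every $\beta\in Q$,
\begin{equation}
\sum_{n\ge0}\nu^n\,\E\bigl(M(\beta,n)\bigr)
=PE\Bigl(\sum_{d\ge1}\sum_{j\ge0}\nu^d\,y^{d-1}\,c_{dj}\,p^j\Bigr),
\label{eq;elliptic}
\end{equation}
where $\sum_jc_j(y,t_1,t_2)\,p^j=\E(M(0,1))$ and the index $dj$ is a product.
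\end{minipage}}
\medskip

For $\Gamma=\Z_k$, the left side is (\ref{eq;hook sum}) with $\phi$ in place of
$\phi_0$, and
\begin{equation}
\sum_jc_jp^j=\sum_{i=1}^k\phi(t_1^{k-i+1}t_2^{1-i})\,\phi(t_1^{i-k}t_2^{i}).
\end{equation}
In particular the sum does not depend on the core, which is Conjecture 8.2 of
\cite{WW}. Eq.~(\ref{eq;elliptic}) also supplies the product expansion asked for
in \cite{AW}.

The proofs occupy the appendices. They rest on the McKay correspondence of
Borisov and Libgober \cite{BL}, made equivariant as in \cite{Wa}, and on the
decomposition into cycles of \cite{DMVV}. For subgroups of $SL_2$ we need only
apply these to the quiver varieties $M(\beta,n)$. The new step concerns the other
groups. We regard $M(\beta,n)^\Gamma$ as a single twisted sector of
$M(\beta,n)$, for a generator of $\Gamma/\Gamma_0$ chosen so that all components
have the same age, and we isolate that sector in the McKay correspondence.
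When $\Gamma\not\subset SL_2$, the space $M(\beta,n)^\Gamma$ may be disconnected.
Our formula sums over its components, and does not single out the component of
free orbits studied in \cite{BZ,Gao}.

To illustrate the formula, let $\Gamma=\Z_3$ act by scalars. The ages are
$0,\frac23,\frac43$, so $\Theta_\Gamma=1$ and
$f_\Gamma=(\nu^{1/3}+y\nu^{2/3}+\nu\chi_1)/(1-y\nu)$. The three partitions of $3$
give
\begin{equation}
\mathrm{Coeff}_\nu(Z)=1+\phi_0(t_1^3)\phi_0(t_2/t_1)+\phi_0(t_2^3)\phi_0(t_1/t_2)
=1+y+\chi_1=\mathrm{Coeff}_\nu\bigl(PE(f_\Gamma)\bigr).
\end{equation}
With $z=\nu^{1/k}$, the right side of (\ref{eq;betti}) is
\begin{equation}
\prod_{j\ge1}\frac1{(1-y^{j-1}z^{3j-2})(1-y^jz^{3j-1})(1-y^{j-1}z^{3j})},
\end{equation}
which is the product conjectured in \cite{GLM}. For $\Z_5$ acting with weights
$(1,2)$, the right side of (\ref{eq;betti}) is
$PE\bigl((z+z^2+yz^3+yz^4+z^5)/(1-yz^5)\bigr)$. This agrees with the 25 terms
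listed in \cite{GLM}.

\appendix
\numberwithin{equation}{section}

\section{Quiver varieties}
\label{sec;quiver}

The spaces $M(\beta,n)$ are Nakajima quiver varieties of affine type, or Hilbert
schemes if $\Gamma_0=1$. We use the following standard facts
\cite{Nak98,Nak99,CB}. The space $M(\beta,n)$ is non-empty exactly when $n\ge0$.
It is then smooth and connected of dimension $2n$, and the symplectic form
$\sigma$ of the Hilbert scheme restricts to a symplectic form on it.

Fix $\beta\in Q^\Gamma$ and $n\ge1$, and put
\begin{equation}
X=M(\beta,n),\qquad V=(\C^2)^n,\qquad W=W_n=\Gamma_0\wr S_n .
\end{equation}
The groups $\Gamma$ and $\T$ act diagonally on $V$.

There is a $\Gamma\times\T$-equivariant projective crepant resolution
$\pi:X\to V/W$. This is well known (compare \cite{Kuz}), and we recall why.
The single point of $M(\beta,0)$ is fixed by scalars, so it is a subscheme
supported at the origin. Adding $n$ distinct free $\Gamma_0$-orbits to it maps a
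dense open subset of $V/W$ injectively into $X$. The image is dense, since $X$ is
irreducible of dimension $2n$. Hence the Hilbert--Chow morphism maps $X$ onto the
variety of cycles
\[
N_\beta[0]+\sum_{i=1}^n\sum_{\gamma\in\Gamma_0}[\gamma v_i],\qquad v_i\in\C^2 .
\]
The normalization of this variety is $V/W$. As $X$ is normal, the morphism lifts
to an equivariant projective birational morphism $\pi$. The ratio of $\sigma^n$
to the volume form of $V/W$ has neither zeros nor poles in codimension one on
$V/W$. It is therefore a unit, and $\pi$ is crepant.

Now choose $g\in\Gamma$ with
\begin{equation}
\det g=e^{-2\pi i/m}.
\end{equation}
Then $g$ generates $\Gamma/\Gamma_0$, so $X^\Gamma=X^g$ and $g^m$ acts trivially
on $X$. We have $g^*\sigma=(\det g)\,\sigma$, as one sees on the locus of distinct
points of the Hilbert scheme. At a point of $X^g$, the form $\sigma$ thus pairs
the eigenspace of $e^{2\pi ij/m}$ perfectly with that of $e^{2\pi i(m-1-j)/m}$,
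for $0\le j<m$. It follows that at every point of $X^g$
\begin{equation}
\age(g)=n\Bigl(1-\frac1m\Bigr).
\label{eq;age}
\end{equation}

\section{Elliptic genera}
\label{sec;mckay}

Let $Y$ be a smooth $\T$-variety with projective fixed locus. Let $u,c$ be
commuting automorphisms of finite order that commute with $\T$. On a component
$F$ of the common fixed locus of $u$, $c$ and $\T$, split $TY|_F$ into
simultaneous eigenbundles. For each Chern root $x$, let $e^{2\pi i\alpha}$, with
$0\le\alpha<1$, be the eigenvalue of $u$. Let $w$ be $e^{-x}$ times the eigenvalue
of $ct$ on the dual direction. Define
\begin{equation}
\E(Y;u,c)=\sum_F\int_Fe(TF)\prod_xy^{\alpha}\phi(p^\alpha w).
\label{eq;twisted}
\end{equation}
The Euler class cancels the poles coming from the Chern roots of $TF$.
We have $\E(Y;1,1)=\E(Y)$. At $p=0$, a factor with $\alpha>0$ becomes $y^\alpha$,
and a factor with $\alpha=0$ becomes $\phi_0(w)$. So (\ref{eq;age}) gives
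\begin{equation}
\E(X;g,1)\big|_{p=0}=y^{\,n(1-1/m)}\chi(X^\Gamma).
\label{eq;left}
\end{equation}
The aim of this appendix is to prove
\begin{equation}
\E(X;g,1)=\frac1{|W|}\sum_{u\in Wg}\ \sum_{c\in Z_W(u)}\E(V;u,c).
\label{eq;mckay}
\end{equation}

We use the following result of \cite{BL} (Definition 3.2 and Theorem 5.3).
Let a finite group $G$ act effectively on a smooth projective variety $P$. Let $D$
be an invariant simple normal crossing $\mathbb Q$-divisor with coefficients less
than one. Assume that $D$ is $G$-normal, that is, the stabilizer of any point
preserves each component of $D$ through that point. The orbifold elliptic class of
$(P,D,G)$ in the Chow group of $P$ is
\begin{equation}
\frac{y^{-\dim P/2}}{|G|}\sum_{uc=cu}\ \sum_{F\subset P^{u,c}}
(\iota_F)_*\Bigl(e(TF)\prod_xy^\alpha\phi(p^\alpha w)\cdot\Phi_D\Bigr).
\label{eq;class}
\end{equation}
Here $F$ runs over the components of $P^{u,c}$, $\iota_F$ is the inclusion, $w$ is
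taken at $t=1$, and $\Phi_D$ is a characteristic class of the components of $D$
which equals $1$ away from $D$. The theorem says that the push-forward of
(\ref{eq;class}) to $P/G$ is the elliptic class of the Kawamata log terminal (klt)
pair $(P/G,\Delta)$, where $K_{P/G}+\Delta$ pulls back to $K_P+D$. The elliptic
class of a klt pair is the push-forward of (\ref{eq;class}), for the trivial
group, from any log resolution with the pulled-back divisor. In particular it is
preserved by push-forward along crepant birational morphisms of pairs.

We add one coordinate, which will separate the twisted sectors. Put
\[
V'=V\oplus\C,\quad X'=X\times\C,\quad g'=(g,e^{2\pi i/m}),\quad
G=\langle W,g'\rangle,\quad \T'=\T\times\C^*,
\]
where $W$ acts trivially on the new coordinate and $\C^*$ acts on it with weight
$t_3$. The group $G/W\simeq\Z_m$ acts effectively on $X'$.
Let $P=\mathbb P(V'\oplus\C)$, and let $(B,\Delta)$ be the quotient of $(P,0)$ by
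$G$. By equivariant completion and resolution, $X'$ has a smooth projective
$\Z_m\times\T'$-equivariant compactification $\bar X$, with $\Z_m$-normal simple
normal crossing boundary, on which $\pi\times\mathrm{id}$ extends to a morphism
$\bar X\to P/W$. Since $\pi$ is proper, $X'$ is the full preimage of $V'/W$.

Let $\psi:\bar X\to B$ be the induced map, and define $D$ by
$K_{\bar X}+D=\psi^*(K_B+\Delta)$. The divisor $D$ lies in the boundary, because
$\pi$ is crepant and $W$ contains no reflections. Its coefficients are less than
one, because $(B,\Delta)$ is klt. The quotient of $(\bar X,D)$ by $\Z_m$ is a
crepant birational model of $(B,\Delta)$. Thus the classes of $(\bar X,D,\Z_m)$
and $(P,0,G)$ have the same push-forward to $B$.

This equality also holds $\T'$-equivariantly, as in \cite{Wa}. Indeed, replace
each space $Y$ by the projective variety
$Y\times_{\T'}(\C^{j+1}\setminus0)^{\dim\T'}$ and apply the same theorem.
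Both classes acquire the same factor, the elliptic class of the base
$(\mathbb P^j)^{\dim\T'}$. This factor is invertible for generic $y$ and can be
cancelled. Letting $j$ grow gives the equality in each degree of the equivariant
Chow group of $B$.

The origin is an isolated $\T'$-fixed point of $B$, and its preimage in $\bar X$
does not meet $D$. By the localization theorem \cite{EG}, we may equate the
contributions of the fixed components lying over it. These are expressions of the
form (\ref{eq;twisted}). A pair $(u,c)$ in the cosets of $(g'^a,g'^b)$ receives
from the new coordinate the factor
\[
\phi_{ab}(t_3)=y^{a/m}\phi\bigl(p^{a/m}e^{-2\pi ib/m}t_3\bigr),\qquad 0\le a,b<m .
\]
After cancelling $y^{-\dim V'/2}/m$, we obtain
\begin{equation}
\sum_{a,b}\phi_{ab}(t_3)\,\E(X;g^a,g^b)
=\sum_{a,b}\phi_{ab}(t_3)\,\frac1{|W|}
\sum_{\substack{u\in Wg^a,\ c\in Wg^b\\ uc=cu}}\E(V;u,c).
\end{equation}
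This is an equality of expansions at the identity of $\T'$, and hence of
meromorphic functions on $\T'$. For generic $y$, the function $\phi_{ab}$ has its
poles exactly at $t_3\in e^{2\pi ib/m}p^{\,\Z-a/m}$. These $m^2$ sets are disjoint,
so the coefficients of each $\phi_{ab}$ on the two sides agree. The coefficient
with $(a,b)\equiv(1,0)$ mod $m$ is (\ref{eq;mckay}).

\section{Wreath products}
\label{sec;wreath}

It remains to evaluate the right side of (\ref{eq;mckay}). For $u\in Wg$ and
$\alpha\in\mathbb Q$, put $V_\alpha=\ker(u-e^{2\pi i\alpha})$. Let $\F(V,u)$ be the
free supercommutative algebra with generators
\begin{equation}
\begin{array}{lll}
\text{even:}& p^\alpha V_\alpha^*\quad(\alpha\ge0),&
 p^\alpha V_{-\alpha}\quad(\alpha>0),\\[2pt]
\text{odd:}& y\,p^\alpha V_\alpha^*\quad(\alpha\ge0),&
 y^{-1}p^\alpha V_{-\alpha}\quad(\alpha>0),
\end{array}
\end{equation}
where the powers of $p$ and $y$ record gradings. Expand in $p$, and then in small
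$t_1,t_2$. By the product formula for $\theta$, $\E(V;u,c)$ is $y^{\age(u)}$ times
the supertrace of $ct$ on $\F(V,u)$. Writing $\sch$ for the supercharacter, we see
that (\ref{eq;mckay}) reads
\begin{equation}
\E(X;g,1)=\sum_{[u]}y^{\age(u)}\,\sch\,\F(V,u)^{Z_W(u)},
\label{eq;fock}
\end{equation}
where $[u]$ runs over the $W$-conjugacy classes in $Wg$.

An element of $Wg$ splits into blocks, one for each cycle of its permutation.
Its class is the multiset of the classes of these blocks. If a block $u_0$ of
length $d$ occurs $j$ times, it contributes $Z_{W_d}(u_0)\wr S_j$ to the
centralizer. The age is additive over the blocks, and $\F$ is their tensor
product. The repeated block therefore contributes the $j$-th graded symmetric
power of the contribution of $u_0$. Hence, for a formal variable $\kappa$ on which
$PE$ also acts,
\begin{equation}
\sum_{n\ge0}\kappa^n\,\E\bigl(M(\beta,n);g,1\bigr)
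=PE\Bigl(\sum_{d\ge1}\kappa^d\,U_d\Bigr),
\label{eq;cycles}
\end{equation}
where $U_d$ is the part of the sum (\ref{eq;fock}) for $n=d$ in which $u$ is a
single $d$-cycle.

Up to conjugacy, such an element acts on $V=(\C^2)^d$ by
\[
u(v_1,\dots,v_d)=(\gamma_1v_d,\gamma_2v_1,\dots,\gamma_dv_{d-1}),
\qquad\gamma_i\in\Gamma_0g .
\]
Let $\gamma=\gamma_1\gamma_d\cdots\gamma_2\in\Gamma_0g^d$ be the action of $u^d$
on the first factor. We need three facts.

\emph{Classes.} Conjugating by $\Gamma_0^d$, we can arrange
$\gamma_2=\dots=\gamma_d=g$. The $\Gamma_0^d$-orbits are then seen to correspond to
the $\Gamma_0$-conjugacy classes of $\gamma$ in $\Gamma_0g^d$. Rotating the cycle
conjugates $\gamma$ by an element of $\Gamma_0g$. So the classes $[u]$ correspond to
the $\Gamma$-conjugacy classes $[\gamma]$ contained in $\Gamma_0g^d$.

\emph{Eigenspaces.} Projection to the first factor identifies $V_\alpha$ with
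$\ker(\gamma-e^{2\pi id\alpha})$. The eigenvalues of $u$ are thus the $d$-th roots
of those of $\gamma$, and
\begin{equation}
\age(u)=A_\gamma+d-1,\qquad V_0\simeq L_\gamma,\qquad
\F(V,u)\simeq\F(\C^2,\gamma)\big|_{p\to p^{1/d}} .
\label{eq;one cycle}
\end{equation}

\emph{Centralizers.} Let $\widetilde W=\langle W_d,g\rangle$, and let $C$ be the
group of elements of $Z_{\widetilde W}(u)$ with trivial permutation. Such an
element $(c_1,\dots,c_d)$ is determined by $c_1\in Z_\Gamma(\gamma)$ through
$c_i=\gamma_ic_{i-1}\gamma_i^{-1}$. Every $c_1\in Z_\Gamma(\gamma)$ occurs, since
these $c_i$ lie in a single coset of $\Gamma_0$. Hence $C\simeq Z_\Gamma(\gamma)$,
compatibly with (\ref{eq;one cycle}). A permutation commuting with a $d$-cycle is
a power of it, and $u$ generates $\widetilde W/W_d$. Therefore
\begin{equation}
\langle u\rangle\,C=Z_{\widetilde W}(u)=\langle u\rangle\,Z_{W_d}(u).
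\label{eq;centralizer}
\end{equation}

We now prove (\ref{eq;main}). The $p^0$ part of $\F(V,u)$ is the algebra of
polynomial differential forms on $V_0\simeq L_\gamma$. Since $u$ acts trivially on
$V_0$, (\ref{eq;centralizer}) shows that $Z_{W_d}(u)$ and $Z_\Gamma(\gamma)$ have
the same invariants in this algebra. So
\begin{equation}
U_d\big|_{p=0}=\sum_{[\gamma]\subset\Gamma_0g^d}y^{A_\gamma+d-1}\chi_\gamma .
\end{equation}
Set $p=0$ in (\ref{eq;cycles}), and substitute $\kappa=\nu^{1/m}y^{1/m-1}$. This
substitution is monomial, so it commutes with $PE$. By (\ref{eq;left}) we get
\begin{equation}
Z_\beta=PE\Bigl(\sum_{d\ge1}\ \sum_{[\gamma]\subset\Gamma_0g^d}
\nu^{d/m}\,y^{A_\gamma+d/m-1}\,\chi_\gamma\Bigr).
\end{equation}
An element $\gamma$ lies in $\Gamma_0g^d$ exactly when $\det\gamma=e^{-2\pi id/m}$,
that is, when $A_\gamma+d/m$ is an integer. For fixed $\gamma$ this means
$d/m=j+1-\{A_\gamma\}$ with $j\ge0$. The exponent of $y$ is then
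$j+\lfloor A_\gamma\rfloor$, and summing over $j$ gives (\ref{eq;main}).

To prove (\ref{eq;elliptic}), let $m=1$ and $g=1$. Then
$Z_{W_d}(u)=\langle u\rangle C$, and (\ref{eq;fock}) for $n=1$ gives
$U_1=\sum_jc_jp^j$. Take $C$-invariants in (\ref{eq;one cycle}), multiply by
$y^{\age(u)}$ and sum over $[\gamma]$. The result is $y^{d-1}\sum_jc_jp^{j/d}$.
The element $u$ acts on the part of $\F(V,u)$ of degree $p^\alpha$ by
$e^{-2\pi i\alpha}$, so its invariants are the terms with integer powers of $p$.
Thus $U_d=y^{d-1}\sum_jc_{dj}p^j$, and (\ref{eq;cycles}) becomes
(\ref{eq;elliptic}).

\section{Betti numbers}
\label{sec;betti}

Restrict to scalars, $t_1=t_2=t$. The variety $H_N$ is projective over an affine
variety which the scalars contract to a point. Its fixed components $F$ are
therefore smooth and projective. Let $i_F$ be the number of conormal directions of
$F$ with negative weight. As $t\to0$, the factor $\phi_0(w)$ tends to $1$ for a
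positive weight and to $y$ for a negative one. Together with the
Bia{\l}ynicki-Birula decomposition \cite{BB}, this gives
\begin{equation}
\lim_{t\to0}\chi(H_N)=\sum_Fy^{i_F}\chi(F),\qquad
b_j(H_N)=\sum_Fb_{j-2i_F}(F).
\end{equation}
Each $\chi_\gamma$ tends to $1$. So (\ref{eq;betti}) follows from (\ref{eq;main})
once we know that the cohomology of each $F$ is spanned by algebraic classes,
since $\chi(F)$ is then $\sum_jb_{2j}(F)y^j$.

For this we use the argument of Ellingsrud and Str{\o}mme \cite{ES}. On
$\Hilb^N(\C^2)\times\Hilb^N(\C^2)$ there is a $GL_2$-equivariant vector bundle
$\mathcal N$ of rank $2N$, with an invariant section vanishing transversally along
the diagonal \cite[\S6]{Nak98}. Its class in equivariant $K$-theory is a sum of
external tensor products of tautological bundles, their duals and representations
of $GL_2$. Restrict it to $F\times F$ and take invariants under the reductive
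group generated by $\Gamma$ and the scalars. We obtain a bundle of rank $\dim F$
with a section whose zero scheme is the diagonal of $F$. After decomposing the
tautological bundles into isotypic parts, the class of this bundle is again a sum
of external products. Hence the class of the diagonal, which is its top Chern
class, has the form $\sum_j\xi_j\otimes\eta_j$ with $\xi_j,\eta_j$ algebraic.
The diagonal acts as the identity on $H^*(F,\mathbb Q)$, so the $\xi_j$ span this
space. This proves (\ref{eq;betti}).

Finally, let $\Gamma$ be diagonal, and let $t_1,t_2\to0$ along a generic
one-parameter subgroup with positive weights. The fixed points are the monomial
ideals, and $\chi(H_N)$ tends to $\sum_{|\lambda|=N}y^{i_\lambda}$, where
$i_\lambda$ counts the negative cotangent weights. The subschemes supported at
the origin form the union of the repelling cells, which are affine spaces of
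dimensions $i_\lambda$ \cite{BB}. The class of the punctual part of $H_N$ is
therefore this limit at $y=[\mathbb A^1]$. Since $\chi_\gamma\to1$ here too, the
generating series of these classes is the right side of (\ref{eq;betti}).

\end{document}
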